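\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\LL}{\mathrm{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}

\begin{document}
\title[The M\'ezard--Parisi formula in high dimension]{The M\'ezard--Parisi formula for Euclidean random matching and the travelling salesman problem in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the optimal matching of independent uniform points in $[0,1]^d$, where an edge costs the $p$-th power of its length in an arbitrary norm. We prove that, as the number of points goes to infinity, the rescaled cost is given by the replica-symmetric formula of M\'ezard and Parisi, up to an error which is exponentially small in $d$ and uniform over all norms. The result covers the bipartite and the non-bipartite problem. It extends to the travelling salesman problem, where it identifies the Beardwood--Halton--Hammersley constant with the prediction of Krauth and M\'ezard to all orders in $1/d$. Only the leading order of these constants was known before. The proof derives the cavity equation directly in the geometric model, from an alternating path argument and the sharp Young inequality.
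\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

\subsection{The random matching problem and its limiting constant}
Let $\{X_i\}_i$ and $\{Y_i\}_i$ be independent uniform points in $[0,1]^d$ and let $p>0$. Let $\|\cdot\|$ be a norm on $\R^d$, normalized so that its unit ball has volume one. The bipartite and the non-bipartite matching costs, per edge and in units of the typical distance between points, are
\begin{equation}\label{eq:costs}
\mathsf A_n:=\frac{n^{p/d}}{n}\min_{\sigma}\sum_{i=1}^n\|X_i-Y_{\sigma(i)}\|^p
\qquad\text{and}\qquad
\mathsf M_n:=\frac{n^{p/d}}{n/2}\min_{S}\sum_{\{i,j\}\in S}\|X_i-X_j\|^p .
\end{equation}
Here $\sigma$ runs over the permutations of $\{1,\dots,n\}$, and $S$ runs over its perfect matchings, with $n$ even. For $p\geq1$, $\mathsf A_n=n^{p/d}W_p^p(\mu^n,\nu^n)$ is the rescaled transport cost between the two empirical measures.

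\medskip
In the plane, $\mathsf A_n$ diverges logarithmically for $p\ge1$ \cite{AKT}, because density fluctuations on all scales contribute. Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} proposed to compute it by linearizing the Monge--Amp\`ere equation, and this ansatz is now well understood. It gives the constant for $p=2$ \cite{AST} and describes the optimal map \cite{AGT,GHO}. Clozeau and Mattesini \cite{CM} showed that it describes the optimal plan also for rough densities and correlated samples. In a nonlinear form, it gives the constant on the torus for every $p\geq1$ \cite{AGGT}.

\medskip
For $d\geq3$ the cost is carried by the microscopic scale, about which the linearization says nothing. The limit of $\mathsf A_n$ exists for the Euclidean norm and $p\ge1$ \cite{BM,BB,GT}; see \cite{Xu,HW} for recent work on boundary conditions and \cite{Yuk} for $\mathsf M_n$. These results rest on subadditivity, and the limit has not been computed in any dimension. What is known about its value concerns large $d$. For $p=1$, Talagrand \cite{Tal} proved that $\mathsf A_n$ is asymptotically $1+O(\frac{\log d}{d})$, and Bertsimas and van Ryzin \cite{BvR} found the leading order of $\mathsf M_n$. At this precision the optimal edges are not distinguished from nearest-neighbour edges.

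\medskip
There is a much finer prediction, due to M\'ezard and Parisi \cite{MP85,MP88}. They solved the \emph{random link} model, in which the distances are replaced by independent variables, and proposed to treat the Euclidean correlations as a perturbation of it. Their solution of the random link model was made rigorous by Aldous \cite{Ald} and W\"astlund \cite{Was}. To the best of our knowledge, its accuracy for the Euclidean problem has only been studied heuristically and numerically \cite{Cerf,HBM,LPS}. The works \cite{Cerf,HBM} put the relative error at $O(d^{-2})$. In this paper we prove that the error is exponentially small in $d$.

\subsection{Cavity ansatz}\label{sec:ansatz}
We recall the prediction in its penalized form, which is due to W\"astlund \cite{Was}. Dilate the cube by $n^{1/d}$ and let every point have at most $b$ partners. Matchings correspond to $b=1$, and $b=2$ will be used for tours. We allow incomplete solutions and charge $\theta>0$ for each missing edge. Equivalently, we maximize the total gain, where the edge $xy$ gains
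\begin{equation}\label{eq:gain}
a(x-y):=(\theta-\|x-y\|^p)_+ .
\end{equation}
Let $g(y)$ be the loss in the optimal gain when the capacity of $y$ is lowered by one. A new point at the origin receives from each neighbour $y$ the \emph{offer} $a(y)-g(y)$. It accepts the $b$ best positive offers, and its own value $g$ is the positive part of the $b$-th best offer.

The ansatz is that the values $g(y)$ of the neighbours are independent copies of $g$. The number of offers above $s\ge0$ is then a Poisson variable, with some mean $\Lambda(s)$, and $\P(g\le s)=\Psi_b(\Lambda(s))$, where
\[
\Psi_1(x):=e^{-x},\qquad\Psi_2(x):=(1+x)e^{-x}.
\]
Put $\alpha:=d/p$. The set $\{a>u\}$ has volume $(\theta-u)^\alpha$, which leads to the \emph{cavity equation}
\begin{equation}\label{eq:cavity}
\Lambda(s)=\alpha\int_0^{\theta-s}(\theta-s-u)^{\alpha-1}\,\Psi_b(\Lambda(u))\,\dd u\quad\text{for }s\in[0,\theta].
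\end{equation}
In the variable $\frac\theta2-s$, this is the equation of M\'ezard and Parisi for $b=1$ and that of Krauth and M\'ezard \cite{KM} for $b=2$, truncated at $\frac\theta2$. It has a unique non-negative solution $\Lambda_\theta$, see Lemma \ref{lem:stab}.

The expected number of accepted offers is $D_b(\Lambda_\theta(0))$, where $D_b(x):=\int_0^x\Psi_b$. The fraction of missing edges is the derivative in $\theta$ of the penalized cost per edge. The predictions for this fraction and for the cost of the complete problem are therefore
\begin{equation}\label{eq:beta}
q(\theta):=1-\tfrac1bD_b(\Lambda_\theta(0))\qquad\text{and}\qquad\beta_b(\alpha):=\int_0^\infty q(\theta)\,\dd\theta .
\end{equation}
The number $\beta_1(\alpha)$ is the limiting cost per edge of the random link matching problem in pseudo-dimension $\alpha$ \cite{Was}. We do not use this fact.

\subsection{Formulation of the main results}
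\begin{theorem}[M\'ezard--Parisi formula]\label{th:matching}
For every $p>0$ there is a constant $C$, depending only on $p$, such that for every $d\geq4p$ and every norm on $\R^d$ whose unit ball has volume one,
\[
\limsup_{n\uparrow\infty}\E\big|\mathsf A_n-\beta_1(\tfrac dp)\big|\le Ce^{-d/1000}
\qquad\text{and}\qquad
\limsup_{n\uparrow\infty}\E\big|\mathsf M_n-\beta_1(\tfrac dp)\big|\le Ce^{-d/1000}.
\]
\end{theorem}
We have not optimized the exponent. Up to an exponentially small error, the limit does not depend on the shape of the unit ball, it depends on $d$ and $p$ only through their ratio, and it is the same for the two matching problems. In particular, the difference between the Euclidean and the random link constants contains no term of order $d^{-2}$, nor of any other polynomial order.

\subsection{Extension to the travelling salesman problem}
Define
\[
\mathsf T_n:=\frac{n^{p/d}}{n}\min_{\sigma}\sum_{i=1}^n\|X_{\sigma(i)}-X_{\sigma(i+1)}\|^p\qquad\text{with }\sigma(n+1):=\sigma(1).
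\]
For $p=1$ and the Euclidean norm, the convergence of $\mathsf T_n$ is the theorem of Beardwood, Halton and Hammersley \cite{BHH}, and Rhee \cite{Rhee} showed that the limit is $1+O(\frac{\log d}{d})$. For the random link version we refer to \cite{KM,WasTSP}.

\begin{theorem}[Krauth--M\'ezard formula]\label{th:tsp}
Under the assumptions of Theorem \ref{th:matching},
\[
\limsup_{n\uparrow\infty}\E\big|\mathsf T_n-\beta_2(\tfrac dp)\big|\le Ce^{-d/1000}.
\]
\end{theorem}

We spell out the classical case. Let $c_{\mathsf A}(d)$, $c_{\mathsf M}(d)$ and $c_{\mathsf T}(d)$ be the limits of $n^{\frac1d-1}$ times the total Euclidean length of the optimal bipartite matching, matching and tour. Let $r_d:=\pi^{-1/2}\Gamma(1+\frac d2)^{1/d}$ be the radius of the Euclidean ball of volume one, and let $\gamma$ be Euler's constant.

\begin{corollary}\label{cor}
As $d\uparrow\infty$, we have
\[
\frac{c_{\mathsf A}(d)}{r_d},\ \frac{2c_{\mathsf M}(d)}{r_d}=\beta_1(d)+O(e^{-d/1000})
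\qquad\text{and}\qquad
\frac{c_{\mathsf T}(d)}{r_d}=\beta_2(d)+O(e^{-d/1000}).
\]
In particular,
\begin{align*}
c_{\mathsf A}(d),\ 2c_{\mathsf M}(d)&=\sqrt{\frac d{2\pi e}}\,(\pi d)^{\frac1{2d}}\Big(1+\frac{1-2\gamma}{d}+o\big(\tfrac1d\big)\Big),\\
c_{\mathsf T}(d)&=\sqrt{\frac d{2\pi e}}\,(\pi d)^{\frac1{2d}}\Big(1+\frac{2-2\gamma-\log2}{d}+o\big(\tfrac1d\big)\Big).
\end{align*}
\end{corollary}
The last expansion was conjectured in \cite{Cerf}. The corollary follows from the two theorems, Stirling's formula and Lemma \ref{lem:expansion}. The proof of Theorem \ref{th:tsp} also applies to the minimal $2$-factor, whose cost lies between the penalized cost and $\mathsf T_n$. Its constant differs from that of the tour \cite{FP}, so the two problems cannot both be described exactly by $\beta_2$.

\subsection{Open problems}
\begin{enumerate}
\item \emph{Sharp rate.} The loop corrections computed in \cite{MP88,LPS} suggest that the error is governed by the shortest cycles of the geometric graph. Our method does not identify its exponential rate.

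\smallskip
\item \emph{Exponents comparable to the dimension.} For $p=d$ one expects $\mathsf A_n$ to approach $\pi^2/6$ as $n\uparrow\infty$ and then $d\uparrow\infty$. The completion in Section \ref{sec:proof} is too expensive in this regime. It would have to be replaced by augmenting paths.

\smallskip
\item \emph{Correlated points.} We use independence through the Mecke formula and the Poincar\'e inequality. It would be interesting to know whether the formula persists for mixing samples such as those of \cite{CM}.
\end{enumerate}

\section{Structure of the proof}

\subsubsection*{General strategy}
Let $\mathsf L_n$ stand for $\mathsf A_n$, $\mathsf M_n$ or $\mathsf T_n$, and let $P_n(\theta)\le\mathsf L_n$ be the corresponding penalized cost per edge. We choose a penalty $\Theta$ for which a point has $K=e^{d/400}$ neighbours on average, and we split
\[
\mathsf L_n-\beta_b(\alpha)=\underbrace{P_n(\Theta)-\beta_b(\alpha)}_{\text{cavity error}}+\underbrace{\mathsf L_n-P_n(\Theta)}_{\text{completion error}}.
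\]
In high dimension, a Poisson process looks locally like a random tree; Penrose \cite{Pen} used this for the minimal spanning tree. However, the comparison holds only up to a limited depth, whereas $g(y)$ depends on the whole configuration. We therefore do not compare with a tree. We examine a single neighbourhood and prove that the offers made in it are nearly Poisson.

\subsubsection*{Control of the cavity error}
We add a small density $\lambda$ of \emph{probes}, which are points that may take an outside option of random value $o$. A probe at $y$ takes its option exactly when $o>g(y)$, so the probes measure the field $g$. The idea of forcing decorrelation by a small random perturbation comes from the pinning lemma of Montanari \cite{Mon}. There are four ingredients.
\begin{itemize}
\item \textbf{Influence.} Inserting a point modifies the optimum along at most $b$ alternating trails, so at most $b$ probes change their decision. Consequently the perturbation of $g$ has expected $\LL^1$-norm $O(\lambda^{-1})$, in every dimension (Proposition \ref{prop:influence}).

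\smallskip
\item \textbf{Fluctuations.} For the same reason, suitable functions of $g$ have spectral density $O(\lambda^{-2})$ (Proposition \ref{prop:fluct}).

\smallskip
\item \textbf{Geometry.} These bounds do not say where the influence and the correlations are located. But the difference of two random neighbours of the origin is spread over an exponentially large volume, by the sharp Young inequality (Lemma \ref{lem:overlap}). Hence two such neighbours hardly interact and are hardly correlated.

\smallskip
\item \textbf{Stability.} An interpolation in the spirit of the Chen--Stein method \cite{Chen} then shows that \eqref{eq:cavity} holds approximately (Proposition \ref{prop:degree}). A quantitative uniqueness statement for \eqref{eq:cavity} concludes (Lemma \ref{lem:stab}).
\end{itemize}

\subsubsection*{Control of the completion error}
At penalty $\Theta$, a fraction $O(K^{-1/2})$ of the edges is missing. We insert them by the usual dyadic construction, as in \cite{BM,BB}. In the bipartite case this requires the leftover points of the two colours to be balanced on large scales, which follows again from the alternating trail property. For tours it requires that the penalized optimum has few cycles. This is also detected by the probes, since a path has only two ends.

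\section{Proofs}

\subsection{Notations and preliminary results}
We treat the three problems together. They have capacity $b$ and $\mathsf c$ colours, where $(b,\mathsf c)$ equals $(1,2)$ for $\mathsf A_n$, $(1,1)$ for $\mathsf M_n$ and $(2,1)$ for $\mathsf T_n$. A complete solution has $e_n:=b\mathsf cn/2$ edges. Two vertices are \emph{compatible} if $\mathsf c=1$ or if their colours differ. We write $\Psi:=\Psi_b$ and $D:=D_b$, and we fix
\begin{equation}\label{eq:param}
K:=e^{d/400},\qquad\Theta:=K^{1/\alpha}=e^{p/400},\qquad\lambda:=K^{-6}.
\end{equation}
The constants in $\lesssim$ and $O(\cdot)$ depend only on $p$; in particular $\Theta\lesssim1$. The notation $o(\cdot)$ refers to $n\uparrow\infty$ with everything else fixed.

Throughout, $\theta\in(0,\Theta]$ and $B:=\{y:\|y\|^p<\theta\}$, so that $|B|=\theta^\alpha\le K$. The image under $a$ of the Lebesgue measure on $B$ has the density
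\begin{equation}\label{eq:k}
k(u):=\alpha(\theta-u)_+^{\alpha-1}\quad\text{for }u\ge0 .
\end{equation}
This function is $\mathrm C^1$ and non-increasing, and $k(0)\le\alpha K\lesssim dK$.

\medskip\noindent
\textbf{Configurations and solutions.} A configuration $\eta$ is a finite set of vertices. Each vertex has a position, a colour, a capacity at most $b$, and possibly an \emph{option} $o\ge0$. Compatible vertices $x,y$ with $x-y\in B$ are joined by an edge of gain $a(x-y)$. An option is regarded as a pendant edge of gain $o$, from its owner to a private dummy vertex. A \emph{solution} is a set of edges and options in which no vertex exceeds its capacity. We denote by $M(\eta)$ the maximal total gain.

To break ties, all vertices, including those inserted below, carry independent uniform labels, which we omit from the notation. We order the edges and options by the labels of their endpoints. Among the solutions of maximal gain, $S(\eta)$ is the one whose indicator is lexicographically largest. This amounts to an infinitesimal additive perturbation of the gains, the same in all configurations, which makes the optimizer unique. We write $|S|$ for the number of edges of $S$, options excluded.

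\begin{lemma}[Alternating trails]\label{lem:trail}
When a vertex $z$ is added to $\eta$, at most $b$ vertices of $\eta$ change the use of their option. If $b=1$ and there are no options, the sets of unmatched vertices of $S(\eta)$ and of $S(\eta+z)$ differ by at most one vertex.
\end{lemma}
\begin{proof}
Let $S:=S(\eta)$ and $S':=S(\eta+z)$. At each vertex, pair the edges of $S\setminus S'$ with those of $S'\setminus S$ until one kind is exhausted. Following the pairings splits $S\triangle S'$ into alternating trails, open or closed. At a vertex $v$, the unpaired edges are all of one kind, and their number is $|\deg_Sv-\deg_{S'}v|$. So switching a trail in $S$ or in $S'$ produces degrees between those of $S$ and $S'$.

No edge is paired at $z$, so a trail which does not end at $z$ avoids $z$. Switching such a trail in both $S$ and $S'$ would give new solutions for $\eta$ and $\eta+z$ with the same sum of gains, contradicting uniqueness. Hence every trail starts at $z$, and there are at most $b$ of them. An option of a vertex of $\eta$ can only be the last edge of a trail, which proves the first claim. In the second setting, either $S=S'$ and $z$ is unmatched, or $z$ is matched and only the other end of the trail changes its status.
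\end{proof}

\noindent
\textbf{The perturbed model.} Let $\T:=\R^d/n^{1/d}\mathbb Z^d$, with $n$ so large that $2\Theta^{1/p}$ times the unit ball embeds in $\T$. From now on, $\eta$ is a Poisson process of vertices of capacity $b$ on $\T$. For each colour, it has \emph{plain} vertices, without option, with intensity $1$. It also has \emph{probes} with intensity $\lambda$, whose options are uniform on $[0,2\Theta]$. The law of $\eta$ does not depend on $\theta$, and it is invariant under translations and under the exchange of the colours.

For $y\in\T$ and a given colour, let $y_j$ denote a plain vertex at $y$ with capacity $j$. We define
\[
g_\eta(y):=M(\eta+y_b)-M(\eta+y_{b-1})\in[0,\theta].
\]
Its law depends neither on $y$ nor on the colour. If a probe with option $o$ is inserted at $y$, the optimal gain becomes $\max\{M(\eta+y_b),\,o+M(\eta+y_{b-1})\}$. Therefore
\begin{equation}\label{eq:probe}
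\text{the inserted probe uses its option if $o>g_\eta(y)$, and does not if $o<g_\eta(y)$.}
\end{equation}
For $Y\subset\eta$, let $\eta^{-Y}$ be the configuration in which the capacities of the vertices of $Y$ are lowered by one. For a plain vertex $y\in\eta$ we set
\[
f_\eta(y):=M(\eta)-M(\eta^{-\{y\}})=g_{\eta-y}(y).
\]

\noindent
\textbf{High dimension.} The decay in $d$ comes from the following lemma.
\begin{lemma}[Overlap estimate]\label{lem:overlap}
For every $\psi\in\LL^2(\T)$,
\[
\int_B\int_B|\psi(y'-y)|\,\dd y\,\dd y'\le K^{-50}\|\psi\|_{\LL^2}.
\]
\end{lemma}
\begin{proof}
The left-hand side equals $\int|\psi|\,\one_B*\one_B$. Since $2\cdot3^{-3/4}\le e^{-0.13}$, the inequality \eqref{eq:young} gives $\|\one_B*\one_B\|_{\LL^2}\le e^{-0.13d}|B|^{3/2}\le K^{-52+3/2}$. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Influence estimates}
We measure the interaction between two inserted vertices of the same colour by
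\[
\Delta(u):=\sum_{j=1}^b\E\big|g_{\eta+0_j}(u)-g_\eta(u)\big|\qquad\text{and}\qquad\mathcal I:=\int_B\int_B\Delta(y'-y)\,\dd y\,\dd y' .
\]
\begin{proposition}[Influence estimates]\label{prop:influence}
For every vertex $z$ and either colour of $y$,
\begin{equation}\label{eq:influence}
\int_\T\E\big|g_{\eta+z}(y)-g_\eta(y)\big|\,\dd y\le\frac{2b\Theta}{\lambda}.
\end{equation}
Moreover $\mathcal I\lesssim K^{-47}$. If $b=2$, the expected number of cycles of $S(\eta)$ is $O(\lambda n)$.
\end{proposition}
\begin{proof}
{\sc Step 1. Interactions. }Consider the probes of the given colour which change the use of their option when $z$ is added. By the Mecke formula \eqref{eq:mecke} and by \eqref{eq:probe}, their expected number is
\[
\frac{\lambda}{2\Theta}\int_\T\int_0^{2\Theta}\P\big(o\text{ lies between }g_\eta(y)\text{ and }g_{\eta+z}(y)\big)\,\dd o\,\dd y
=\frac\lambda{2\Theta}\int_\T\E|g_{\eta+z}(y)-g_\eta(y)|\,\dd y .
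\]
By Lemma \ref{lem:trail} this is at most $b$, which proves \eqref{eq:influence}. Thus $\|\Delta\|_{\LL^1}\lesssim\lambda^{-1}$ and $\|\Delta\|_{\LL^\infty}\lesssim1$, whence $\|\Delta\|_{\LL^2}\lesssim K^3$. Lemma \ref{lem:overlap} gives the bound on $\mathcal I$.

\medskip
{\sc Step 2. Cycles. }Let $b=2$. Denote by $\pi(u)$ the probability that the inserted vertices $0_1$ and $u_1$, of capacity one, are the two ends of a path of $S(\eta+0_1+u_1)$.

Probes with $o>\Theta$ always use their option, so they act as plain vertices of capacity one. They have intensity $\lambda/2$. The component of $0_1$ in $S(\eta+0_1)$ is a path starting at $0_1$, and such a probe can only be its other end. The Mecke formula therefore gives $\frac\lambda2\int_\T\pi\le1$. Since $\pi\le1$, we obtain $\|\pi\|_{\LL^2}\lesssim K^3$.

The expected number of cycles of $S(\eta)$ containing a probe is at most $\lambda n$. Any other cycle contains a plain vertex $x$ with two plain partners $y,y'\in x+B$. By optimality, removing the edges $xy$ and $xy'$ from $S(\eta)$ leaves $S((\eta-x)^{-\{y,y'\}})$. In this solution, $y$ and $y'$ are the ends of a path. By the Mecke formula and Lemma \ref{lem:overlap}, the expected number of such triples is at most
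\[
n\int_B\int_B\pi(y'-y)\,\dd y\,\dd y'\lesssim nK^{-47}\le\lambda n.\qedhere
\]
\end{proof}

\subsection{Fluctuation estimates}
Fix a colour. For $s\geq-1$ we set
\[
G_\eta(s):=\int_B\big(a(y)-g_\eta(y)-s\big)_+\dd y\qquad\text{and}\qquad G(s):=\E\,G_\eta(s).
\]
\begin{proposition}[Fluctuation estimates]\label{prop:fluct}
We have $\E\sup_{s\geq-1}|G_\eta(s)-G(s)|\lesssim K^{-5}$.
\end{proposition}
\begin{proof}
For $t\in(0,2\Theta]$, consider the stationary centred field
\[
Z_t(y):=(t-g_\eta(y))_+-\E(t-g_\eta(y))_+ .
\]
We first bound its spectral density, then its averages over subsets of $B$, and finally we make the estimate uniform in $s$.

\medskip
{\sc Step 1. Spectral density. }We claim that
\begin{equation}\label{eq:spectral}
\E\Big(\int_\T\phi Z_t\Big)^2\lesssim\frac n{\lambda^2}\quad\text{for every measurable }\phi:\T\to[-1,1].
\end{equation}
Let $N$ be the sum of $\phi(y)$ over those probes $(y,o)\in\eta$ of the given colour which have $o<t$ and use their option. Let
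\[
T(\eta):=\frac\lambda{2\Theta}\int_\T\phi(y)(t-g_\eta(y))_+\,\dd y .
\]
By Lemma \ref{lem:trail}, adding a vertex changes $N$ by at most $3$. The total intensity of $\eta$ is at most $4n$, so the Poincar\'e inequality \eqref{eq:poincare} gives $\Var N\le36n$.

The Mecke formula and \eqref{eq:probe} give $\E N=\E T$ and
\[
\E[NT]=\frac\lambda{2\Theta}\int_\T\int_0^t\phi(y)\,\E\big[\one_{\{g_\eta(y)<o\}}\,T(\eta+(y,o))\big]\,\dd o\,\dd y .
\]
If we replace $T(\eta+(y,o))$ by $T(\eta)$, the right-hand side becomes $\E T^2$. By \eqref{eq:influence} we have $\E|T(\eta+z)-T(\eta)|\le b$ for every $z$. Hence $|\E[NT]-\E T^2|\le b\lambda n\le2n$, and
\[
\Var T\le\operatorname{Cov}(N,T)+2n\le6\sqrt{n\Var T}+2n .
\]
This yields $\Var T\le40n$, which proves \eqref{eq:spectral}.

\medskip
{\sc Step 2. Local averages. }Let $C_t(u):=\E[Z_t(0)Z_t(u)]$. For a character $\chi$ of $\T$, stationarity gives
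\[
\widehat C_t(\chi):=\int_\T C_t\bar\chi=\frac1n\E\Big|\int_\T Z_t\bar\chi\Big|^2 .
\]
Thus $0\le\widehat C_t\lesssim\lambda^{-2}$ by \eqref{eq:spectral}. Applying Parseval's identity to $C_t$ and to $Z_t$, we find
\[
\|C_t\|_{\LL^2}^2=\frac1n\sum_\chi\widehat C_t(\chi)^2\lesssim\frac1{\lambda^2n}\sum_\chi\widehat C_t(\chi)=\frac1{\lambda^2n}\E\|Z_t\|_{\LL^2}^2\lesssim K^{12}.
\]
By Lemma \ref{lem:overlap}, every measurable $A\subset B$ satisfies
\begin{equation}\label{eq:localavg}
\E\Big(\int_AZ_t\Big)^2\le\int_B\int_B|C_t(y'-y)|\,\dd y\,\dd y'\lesssim K^{-44}.
\end{equation}

\medskip
{\sc Step 3. Uniformity in $s$. }Let $\delta:=K^{-6}$ and $A_i:=\{y\in B:i\delta\le a(y)<(i+1)\delta\}$. Rounding $a(y)$ down and $s$ up to multiples of $\delta$ changes $G_\eta(s)$ and $G(s)$ by at most $2\delta K$. Since $a(y)-s\le\Theta+1\le2\Theta$, we obtain
\[
\sup_{s\geq-1}|G_\eta(s)-G(s)|\le4\delta K+\sum_i\ \sum_{t\in\delta\mathbb Z\cap(0,2\Theta]}\Big|\int_{A_i}Z_t\Big| .
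\]
The double sum has $O(\delta^{-2})$ non-zero terms. By \eqref{eq:localavg}, its expectation is $O(K^{12-22})$.
\end{proof}

\subsection{The approximate cavity equation}
\begin{proposition}[Degree of a typical vertex]\label{prop:degree}
Let $\deg$ be the number of edges of $S(\eta+0_b)$ at the inserted vertex $0_b$. Then, uniformly in $\theta\in(0,\Theta]$,
\[
\big|\E\deg-b(1-q(\theta))\big|\lesssim dK^{-2}.
\]
\end{proposition}
\begin{proof}
In this proof, the \emph{neighbours} are the vertices of $\eta$ in $B$ which are compatible with $0_b$. Let $\xi$ be the point process on $\R$ formed by the offers $v_y:=a(y)-f_\eta(y)$ of the plain neighbours $y$. By the Mecke formula, its intensity measure $\mathsf m$ satisfies
\begin{equation}\label{eq:Lambda}
\Lambda(s):=\mathsf m((s,\infty))=\int_0^\theta k(u)\,\P\big(g_\eta(0)<u-s\big)\,\dd u
\quad\text{and}\quad\int(v-s)_+\,\mathsf m(\dd v)=G(s).
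\end{equation}
In particular $\mathsf m$ has a density bounded by $k(0)$. So $\Lambda$ is $k(0)$-Lipschitz on $\R$, and it vanishes on $[\theta,\infty)$.

For a finite multiset $\zeta\subset\R$, $0\le j\le b$ and $s\geq-1$, let $H_{j,s}(\zeta)$ be the sum of the $j$ largest among the numbers $(v-s)_+$, $v\in\zeta$, padded with zeros. Equivalently,
\[
H_{j,s}(\zeta)=\int_s^\infty\min\{\#(\zeta\cap(u,\infty)),j\}\,\dd u .
\]
We also put $D_0:=0$.

\medskip
{\sc Step 1. The offers are nearly Poisson. }We show that
\begin{equation}\label{eq:poisson}
\Big|\E H_{j,s}(\xi)-\int_s^\infty D_j(\Lambda(u))\,\dd u\Big|\lesssim K^{-5}.
\end{equation}
We may assume $j\ge1$. A Poisson variable $U$ of mean $x$ satisfies $\E\min\{U,j\}=D_j(x)$. So the integral in \eqref{eq:poisson} equals $\E H_{j,s}(\Pi)$, where $\Pi$ is a Poisson process of intensity $\mathsf m$.

For $t\in[0,1]$, keep each offer of $\xi$ independently with probability $t$, and add an independent Poisson process of intensity $(1-t)\mathsf m$. Call the result $\zeta_t$ and let $h(t):=\E H_{j,s}(\zeta_t)$. We have to estimate $h(1)-h(0)$.

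Adding a point $v$ to $\zeta$ increases $H_{j,s}(\zeta)$ by $(v-w(\zeta))_+$. Here $w(\zeta)$ is the maximum of $s$ and the $j$-th largest point of $\zeta$, and $w(\zeta):=s$ if $\zeta$ has fewer than $j$ points. Differentiating the thinning probabilities and the Poisson weights gives
\[
h'(t)=\E\sum_y\big(v_y-w(\zeta_t^{\setminus y})\big)_+-\E\,G\big(w(\zeta_t)\big),
\]
where $y$ runs over the plain neighbours and $\zeta_t^{\setminus y}$ is $\zeta_t$ without the offer of $y$. By the Mecke formula, the first term equals
\[
\int_B\E\big(a(y)-g_\eta(y)-w^y\big)_+\dd y .
\]
Here $w^y$ is computed like $w(\zeta_t)$, with the same thinning and the same additional Poisson process, but each offer $a(y')-f_\eta(y')$ is replaced by $a(y')-f_{\eta+y_b}(y')$. Using the Mecke formula again,
\[
\E|w^y-w(\zeta_t)|\le\E\sum_{y'}|f_{\eta+y_b}(y')-f_\eta(y')|=\int_B\E|g_{\eta+y_b}(y')-g_\eta(y')|\,\dd y'\le\int_B\Delta(y'-y)\,\dd y' .
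\]
Since $w(\zeta_t)\ge-1$ does not depend on $y$, it follows that
\[
|h'(t)|\le\mathcal I+\E\big|G_\eta(w(\zeta_t))-G(w(\zeta_t))\big| .
\]
Propositions \ref{prop:influence} and \ref{prop:fluct} now give \eqref{eq:poisson}.

\medskip
{\sc Step 2. The losses are nearly additive. }Define
\[
V_{j,s}:=\max_{Y}\Big(\sum_{y\in Y}(a(y)-s)+M(\eta^{-Y})-M(\eta)\Big),
\]
where $Y$ runs over the sets of at most $j$ neighbours. Then $V_{j,0}=M(\eta+0_j)-M(\eta)$. We claim that
\begin{equation}\label{eq:additive}
\E|V_{j,s}-H_{j,s}(\xi)|\lesssim K^{-5}.
\end{equation}
Both variables lie in $[0,4\Theta]$, and the probability that some neighbour is a probe is at most $\lambda K=K^{-5}$. Suppose that all the neighbours are plain. Then $H_{j,s}(\xi)$ is obtained from $V_{j,s}$ by replacing $M(\eta)-M(\eta^{-Y})$ with $\sum_{y\in Y}f_\eta(y)$. This changes nothing if $\#Y\le1$. If $b=2$ and $Y=\{y,y'\}$, the error is
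\[
\big|M(\eta^{-\{y\}})-M(\eta^{-\{y,y'\}})-f_\eta(y')\big| .
\]
By the Mecke formula, the sum of these errors over all pairs of plain neighbours has expectation at most
\[
\int_B\int_B\E|g_{\eta+y_1}(y')-g_{\eta+y_2}(y')|\,\dd y\,\dd y'\le\mathcal I .
\]
This proves \eqref{eq:additive}.

\medskip
{\sc Step 3. The equation for $\Lambda$. }We have $g_\eta(0)=V_{b,0}-V_{b-1,0}$. For $s\in[0,\theta]$ we also have the identities
\[
(H_{b,0}-H_{b-1,0}-s)_+=H_{b,s}-H_{b-1,s}\qquad\text{and}\qquad D_b-D_{b-1}=1-\Psi .
\]
Hence \eqref{eq:poisson} and \eqref{eq:additive} yield
\[
\Big|\E(g_\eta(0)-s)_+-\int_s^\theta\big(1-\Psi(\Lambda(u))\big)\,\dd u\Big|\lesssim K^{-5}.
\]
With $F(u):=\P(g_\eta(0)<u)$, this says that $R(s):=\int_s^\theta(F-\Psi(\Lambda))$ is $O(K^{-5})$ uniformly on $[0,\theta]$. By \eqref{eq:Lambda}, $\Lambda(s)=\int_0^\theta k(s+u)F(u)\,\dd u$ for $s\in[0,\theta]$. An integration by parts gives
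\[
\Big|\Lambda(s)-\int_0^\theta k(s+u)\Psi(\Lambda(u))\,\dd u\Big|=\Big|k(s)R(0)+\int_0^\theta k'(s+u)R(u)\,\dd u\Big|\le2k(0)\sup|R|\lesssim dK^{-4}.
\]
So $\Lambda$ solves \eqref{eq:cavity} approximately. By Lemma \ref{lem:stab} and \eqref{eq:beta},
\begin{equation}\label{eq:D0}
\big|D(\Lambda(0))-b(1-q(\theta))\big|\lesssim dK^{-3}.
\end{equation}

\medskip
{\sc Step 4. The degree. }The partners of $0_b$ form a maximizer in the definition of $V_{b,0}$. Therefore $V_{b,s}\geq V_{b,0}-s\deg$ for all $s\geq-1$. With $\varepsilon:=K^{-3}$ we get
\[
\frac{V_{b,0}-V_{b,\varepsilon}}{\varepsilon}\le\deg\le\frac{V_{b,-\varepsilon}-V_{b,0}}{\varepsilon}.
\]
We take expectations and use \eqref{eq:poisson} and \eqref{eq:additive}. Since $D\circ\Lambda$ is $k(0)$-Lipschitz,
\[
|\E\deg-D(\Lambda(0))|\lesssim\varepsilon^{-1}K^{-5}+k(0)\varepsilon\lesssim dK^{-2}.
\]
Together with \eqref{eq:D0}, this finishes the proof.
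\end{proof}

\subsection{Proof of Theorems \ref{th:matching} and \ref{th:tsp}}\label{sec:proof}
We dilate the original points by $n^{1/d}$, so that they lie in $Q_n:=[0,n^{1/d}]^d$. For a set $S$ of edges between them, let $\cost(S):=\sum_{xy\in S}\|x-y\|^p$. The penalized cost is
\[
P_n(\theta):=\frac1{e_n}\min_S\big(\cost(S)+\theta(e_n-|S|)\big)=\theta-\frac{M_n(\theta)}{e_n}.
\]
The minimum runs over the sets of edges between compatible points with all degrees at most $b$, and $M_n(\theta)$ is the maximal gain of the original points in $Q_n$. Complete solutions are competitors, so $P_n(\theta)\le\mathsf L_n$.

\medskip
{\sc Step 1. The penalized cost. }We show that, for every $\theta\in(0,\Theta]$,
\begin{equation}\label{eq:penalized}
\limsup_{n\uparrow\infty}\E\Big|P_n(\theta)-\int_0^\theta q\Big|\lesssim dK^{-2}.
\end{equation}
We count the edges of $S(\eta)$ from their endpoints. The Mecke formula and Proposition \ref{prop:degree} handle the plain vertices, and the probes contribute $O(\lambda n)$. This gives
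\begin{equation}\label{eq:edges}
\E|S(\eta)|=e_n\big(1-q(\theta)+O(dK^{-2})\big).
\end{equation}
As a function of $\theta$, $M(\eta)$ is a maximum of finitely many affine functions. Its derivative is $|S(\eta)|$ for all but finitely many $\theta$. At $\theta=0$ only the options contribute, so $\E M(\eta)\lesssim\lambda n$ there. Integrating \eqref{eq:edges}, we obtain
\begin{equation}\label{eq:value}
\E M(\eta)=e_n\Big(\theta-\int_0^\theta q+O(dK^{-2})\Big).
\end{equation}

We identify $\T$ with $Q_n$. We realize the plain vertices of each colour as an initial segment, of independent Poisson length with mean $n$, of the corresponding sequence $\{n^{1/d}X_i\}_i$ or $\{n^{1/d}Y_i\}_i$. The graph on the torus and the graph in the cube become identical after deleting:
\begin{itemize}
\item the probes;
\item the vertices which belong to only one of the two configurations;
\item the vertices within distance $\Theta^{1/p}$ of $\partial Q_n$.
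\end{itemize}
The expected number of these vertices is $O(\lambda n)+o(n)$, and each deletion changes the optimal gain by at most $2b\Theta$. Hence $\E|M(\eta)-M_n(\theta)|\lesssim\lambda n+o(n)$. Finally, $\Var M_n(\theta)\lesssim n$ by the Efron--Stein inequality \eqref{eq:ES}. So \eqref{eq:penalized} follows from \eqref{eq:value}.

\medskip
{\sc Step 2. A nearly complete solution. }We construct a set $S_0$ of edges between the original points, which is a matching if $b=1$ and a union of disjoint paths if $b=2$. With $m_0:=e_n-|S_0|$, it will satisfy
\begin{equation}\label{eq:S0}
\limsup_{n\uparrow\infty}\frac{\E\cost(S_0)}{e_n}\le\beta_b(\alpha)+O(dK^{-2})
\qquad\text{and}\qquad
\limsup_{n\uparrow\infty}\frac{\E m_0}{n}\lesssim K^{-1/2}.
\end{equation}

If $b=1$, let $S_0$ be the optimizer of $P_n(\Theta)$, with ties broken by labels as before. The first bound follows from \eqref{eq:penalized}. For the second, let $\Theta':=(1-\frac1\alpha)\Theta$, so that $(\Theta')^\alpha\geq K/4$. Using $S_0$ as a competitor for $P_n(\Theta')$ gives
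\[
\frac{m_0}{e_n}\le\frac{P_n(\Theta)-P_n(\Theta')}{\Theta-\Theta'} .
\]
By \eqref{eq:penalized} and the tail bound \eqref{eq:tail}, the expectation of the right-hand side is asymptotically at most $2K^{-1/2}+O(d^2K^{-2})\lesssim K^{-1/2}$.

If $b=2$, we start from $S(\eta)$ at $\theta=\Theta$. The cost of its edges equals $\Theta|S(\eta)|-M(\eta)$ plus the value of the options it uses. By \eqref{eq:edges} and \eqref{eq:value}, the expectation of this cost is at most $n(\int_0^\Theta q+O(dK^{-2}))$. We remove the options, one edge from each cycle, and all the edges incident to the vertices listed in Step 1. What remains is a union $S_0$ of disjoint paths on the original points. By Proposition \ref{prop:influence}, we have removed $O(\lambda n)+o(n)$ edges on average. So \eqref{eq:S0} follows from \eqref{eq:edges} and \eqref{eq:tail}. We regard isolated points as paths, so that $m_0$ is the number of paths.

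\medskip
{\sc Step 3. Completion. }Let $u_1,\dots,u_d$ be an Auerbach basis of the norm, see \eqref{eq:auerbach}. The parallelepiped $\sum_i[0,1)u_i$ has diameter at most $d$ and volume at least $2^{-d}$. Its dilate $\mathcal P$ of volume $K$ therefore has diameter at most $2dK^{1/d}\lesssim d$.

We enclose $Q_n$ in a translate of $2^J\mathcal P$ with $2^J\le C'n^{1/d}$, where $C'$ may depend on $d$ and on the norm. We subdivide it dyadically and call the resulting translates of $2^j\mathcal P$ the cells of level $j$. The number $N_j$ of those which meet $Q_n$ satisfies
\begin{equation}\label{eq:Nj}
\frac{N_j}n\le(C')^d2^{-jd}\quad\text{for }j\le J,\qquad\text{and}\qquad\lim_{n\uparrow\infty}\frac{N_j}{n}=\frac{2^{-jd}}K\quad\text{for fixed }j.
\end{equation}

For $j=0,\dots,J$ in turn, we add edges inside the cells of level $j$ for as long as possible. If $b=1$, an added edge joins two compatible unmatched points. If $b=2$, it joins ends of two different paths. Let $m_{j+1}$ be the number of edges still missing after stage $j$. We claim that
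\begin{equation}\label{eq:mj}
\E m_{j+1}\le\sqrt{2nN_j}.
\end{equation}
If $\mathsf c=1$, then after stage $j$ each cell contains at most one unmatched point, or the ends of at most one path. Hence $m_{j+1}\le\min\{n,N_j\}$, which gives \eqref{eq:mj}.

If $\mathsf c=2$, let $\kappa_P$ be the number of points of the first colour in the cell $P$ left unmatched by $S_0$, minus the same number for the second colour. Edges added inside $P$ do not affect this difference, so $m_{j+1}\le\sum_P|\kappa_P|$, where $P$ runs over the cells of level $j$. Exchanging the colours shows that $\E\kappa_P=0$. By Lemma \ref{lem:trail}, deleting one of the $2n$ points changes at most one of the numbers $\kappa_P$, and by at most one. Summing \eqref{eq:ES} over the cells gives $\sum_P\E\kappa_P^2\le2n$. Then \eqref{eq:mj} follows from the Cauchy--Schwarz inequality.

After stage $J$ we have a perfect matching if $b=1$. If $b=2$ we have a Hamiltonian path, which we close at a cost $o(n)$, since $p<d$. Stage $j$ adds at most $m_j$ edges, each of cost $O(d^p2^{jp})$. Therefore
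\[
\E\mathsf L_n\le\frac{\E\cost(S_0)}{e_n}+O(d^p)\Big(\frac{\E m_0}n+\sum_{j<J}2^{jp}\sqrt{\frac{N_j}{n}}\Big)+o(1).
\]
Since $p\le d/4$, \eqref{eq:Nj} and dominated convergence show that the sum tends to $K^{-1/2}\sum_{j\geq0}2^{j(p-d/2)}\lesssim K^{-1/2}$. In view of \eqref{eq:S0},
\begin{equation}\label{eq:upper}
\limsup_{n\uparrow\infty}\E\mathsf L_n\le\beta_b(\alpha)+O(d^pK^{-1/2}).
\end{equation}

\medskip
{\sc Step 4. Conclusion. }By \eqref{eq:tail} and $\alpha\geq4$, we have $\int_\Theta^\infty q\le\Theta K^{-1/2}$. Hence \eqref{eq:penalized} gives
\[
\limsup_{n\uparrow\infty}\E|P_n(\Theta)-\beta_b(\alpha)|\lesssim K^{-1/2}.
\]
Since $\mathsf L_n\geq P_n(\Theta)$, we have
\[
\E|\mathsf L_n-\beta_b(\alpha)|\le\E\mathsf L_n-\beta_b(\alpha)+2\,\E|P_n(\Theta)-\beta_b(\alpha)| .
\]
By \eqref{eq:upper}, the upper limit of the right-hand side is $O(d^pe^{-d/800})$, which is $O(e^{-d/1000})$.\qed

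\appendix
\section{Probabilistic and analytic tools}
We collect the classical results used above. Let $\eta$ be a Poisson process with finite intensity measure $\mu$. For every non-negative or integrable $F$, the Mecke formula \cite[Chapter 4]{LP} reads
\begin{equation}\label{eq:mecke}
\E\sum_{\substack{z_1,\dots,z_l\in\eta\\ \text{distinct}}}F(z_1,\dots,z_l,\eta)=\int\E F(z_1,\dots,z_l,\eta+z_1+\dots+z_l)\,\mu^{\otimes l}(\dd z).
\end{equation}
For every square integrable $F$, the Poincar\'e inequality \cite[Chapter 18]{LP} reads
\begin{equation}\label{eq:poincare}
\Var F(\eta)\le\int\E\big(F(\eta+z)-F(\eta)\big)^2\mu(\dd z).
\end{equation}
Let $F$ be a square integrable function of finitely many independent variables, and let $F^{(i)}$ be any function of all of them but the $i$-th. The Efron--Stein inequality \cite[Chapter 3]{BLM} states that
\begin{equation}\label{eq:ES}
\Var F\le\sum_i\E(F-F^{(i)})^2 .
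\end{equation}
The sharp Young inequality of Beckner \cite{Bec}, for the exponents $(\frac43,\frac43,2)$, is
\begin{equation}\label{eq:young}
\|\phi*\psi\|_{\LL^2(\R^d)}\le\big(2\cdot3^{-3/4}\big)^d\|\phi\|_{\LL^{4/3}(\R^d)}\|\psi\|_{\LL^{4/3}(\R^d)}.
\end{equation}
Finally, every norm on $\R^d$ has an Auerbach basis, that is, a basis $u_1,\dots,u_d$ with
\begin{equation}\label{eq:auerbach}
\max_i|t_i|\le\Big\|\sum_it_iu_i\Big\|\le\sum_i|t_i|\quad\text{for all }t\in\R^d .
\end{equation}
It is obtained by maximizing the determinant over $d$-tuples of unit vectors.

\section{Analysis of the cavity equation}
Let $\alpha\geq4$, let $\theta>0$ be arbitrary, and let $k$ be as in \eqref{eq:k}. For measurable $\Lambda:[0,\theta]\to[0,\infty)$ we put
\[
\mathcal S\Lambda(s):=\int_0^\theta k(s+u)\Psi(\Lambda(u))\,\dd u,
\]
so that \eqref{eq:cavity} reads $\Lambda=\mathcal S\Lambda$. The idea of comparing the two extremal solutions through a conservation law comes from the work on the random link model and on trees, see \cite{Was,Sal}. We need a quantitative version of it.

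\begin{lemma}[Stability]\label{lem:stab}
The equation \eqref{eq:cavity} has a unique non-negative solution $\Lambda_\theta$. If $\Lambda\geq0$ satisfies $\sup_{[0,\theta]}|\Lambda-\mathcal S\Lambda|\le\varepsilon$, then
\[
|D(\Lambda(0))-D(\Lambda_\theta(0))|\le2\varepsilon(1+\theta^\alpha).
\]
Moreover,
\begin{equation}\label{eq:tail}
1-\theta^\alpha\le q(\theta)\le\theta^{-\alpha/2}.
\end{equation}
\end{lemma}
\begin{proof}
{\sc Step 1. Extremal solutions. }Fix $\varepsilon\geq0$ and define
\[
\Lambda^-_0:=0,\qquad\Lambda^+_j:=\mathcal S\Lambda^-_j+\varepsilon,\qquad\Lambda^-_{j+1}:=(\mathcal S\Lambda^+_j-\varepsilon)_+ .
\]
The map $\mathcal S$ reverses the order. By induction, $\Lambda_j^-$ increases, $\Lambda^+_j$ decreases and $\Lambda_j^-\le\Lambda_j^+$. Also by induction, every $\Lambda\ge0$ with $|\Lambda-\mathcal S\Lambda|\le\varepsilon$ lies between $\Lambda_j^-$ and $\Lambda_j^+$. Let $\Lambda^\pm$ be the limits and let $U^\pm:=\mathcal S\Lambda^\mp$. Then $|U^\pm-\Lambda^\pm|\le\varepsilon$.

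\medskip
{\sc Step 2. Conservation law. }The bilinear form
\[
\mathcal B(\phi,\psi):=-\int_0^\theta\int_0^\theta k'(s+u)\phi(s)\psi(u)\,\dd s\,\dd u
\]
is symmetric, its kernel is non-negative, and $\mathcal B(1,1)=\theta^\alpha$. Since $U^\pm(\theta)=0$ and $D'=\Psi$,
\[
D(U^\pm(0))=-\int_0^\theta\Psi(U^\pm)(U^\pm)'=\mathcal B\big(\Psi(U^\pm),\Psi(\Lambda^\mp)\big).
\]
As $\Psi$ is $1$-Lipschitz and bounded by $1$, both numbers are within $\varepsilon\theta^\alpha$ of $\mathcal B(\Psi(\Lambda^+),\Psi(\Lambda^-))$. As $D$ is $1$-Lipschitz, we obtain
\begin{equation}\label{eq:gap}
D(\Lambda^+(0))-D(\Lambda^-(0))\le2\varepsilon(1+\theta^\alpha).
\end{equation}

For $\varepsilon=0$ this gives $\Lambda^+(0)=\Lambda^-(0)$, because $D$ is strictly increasing. In other words, $\int_0^\theta k\,(\Psi(\Lambda^-)-\Psi(\Lambda^+))=0$. Since $k>0$ on $[0,\theta)$ and $\Psi$ is strictly decreasing, $\Lambda^+=\Lambda^-$ almost everywhere, and hence everywhere. This function is the unique solution $\Lambda_\theta$. For $\varepsilon>0$, both $\Lambda$ and $\Lambda_\theta$ lie between $\Lambda^-$ and $\Lambda^+$, so \eqref{eq:gap} gives the stability estimate.

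\medskip
{\sc Step 3. Proof of \eqref{eq:tail}. }Let $x:=\Lambda_\theta(0)$. The function $\Lambda_\theta=\mathcal S\Lambda_\theta$ is non-increasing, so $\theta^\alpha\Psi(x)\le x\le\theta^\alpha$. The lower bound follows from $D(x)\le x$. For the upper bound, we note that $q(\theta)=\frac1b\int_x^\infty\Psi\le\Psi(x)$ and $\Psi(x)^2\le\theta^{-\alpha}x\Psi(x)\le\theta^{-\alpha}$.
\end{proof}

\begin{lemma}[First-order expansion]\label{lem:expansion}
As $\alpha\uparrow\infty$, we have $\alpha(\beta_1(\alpha)-1)\to1-2\gamma$ and $\alpha(\beta_2(\alpha)-1)\to2-2\gamma-\log2$.
\end{lemma}
\begin{proof}
Write $q_\alpha(w)$ for the value of $q$ at $\theta=w^{1/\alpha}$. Then
\begin{equation}\label{eq:expand}
\alpha(\beta_b(\alpha)-1)=\int_0^\infty\big(q_\alpha(w)-\one_{\{w<1\}}\big)w^{\frac1\alpha-1}\,\dd w .
\end{equation}
By \eqref{eq:tail}, the integrand is dominated by $\min\{1,w^{-5/4}\}$.

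Fix $w$. The function $\tilde\Lambda(s):=\Lambda_\theta(\theta s/\alpha)$, extended by zero for $s>\alpha$, solves
\[
\tilde\Lambda(s)=w\int_0^\infty\Big(1-\frac{s+u}\alpha\Big)_+^{\alpha-1}\Psi(\tilde\Lambda(u))\,\dd u .
\]
We have $(1-\frac u\alpha)_+^{\alpha-1}\to e^{-u}$ in $\LL^1(0,\infty)$. Therefore $\sup_s|\tilde\Lambda(s)-x_\alpha e^{-s}|\to0$, where $x_\alpha:=w\int_0^\infty e^{-u}\Psi(\tilde\Lambda(u))\,\dd u\in[0,w]$. Every limit point $x$ of $x_\alpha$ is positive and satisfies
\[
x=w\int_0^\infty e^{-u}\Psi(xe^{-u})\,\dd u=w\frac{D(x)}x .
\]
Since $D$ is concave, $x\mapsto x^2/D(x)$ is an increasing bijection of $(0,\infty)$. Hence $q_\alpha(w)\to1-\frac1bD(x)$, where $x$ is determined by $x^2/D(x)=w$.

We pass to the limit in \eqref{eq:expand} and integrate by parts. The limit is
\[
\frac1b\int_0^\infty\log\Big(\frac{x^2}{D(x)}\Big)\Psi(x)\,\dd x=\frac2b\int_0^\infty\Psi(x)\log x\,\dd x+1-\log b .
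\]
We conclude with $\int_0^\infty e^{-x}\log x\,\dd x=-\gamma$ and $\int_0^\infty xe^{-x}\log x\,\dd x=1-\gamma$.
\end{proof}

\end{document}
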